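# Uniqueness for superprocesses with interactive branching, and for their genealogies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the martingale problem for a superprocess on $\mathbb R^d$ is well posed when its branching rate, diffusion matrix and drift are Lipschitz functions of the position and of the whole population, the first two being nondegenerate. The result holds in every dimension and needs no smallness or structural assumption. We also prove well-posedness for the corresponding genealogy-valued process.

## 1. The problem and the results

Let $\mathcal M$ be the space of finite measures on $\mathbb R^d$. For a signed measure $\nu$ put
$$\|\nu\|=\sup\{|\nu(\phi)|:\ |\phi|\le1,\ \operatorname{Lip}\phi\le1\}.$$
Given functions $a,b,\gamma,g$ on $\mathcal M\times\mathbb R^d$, write $A^\mu=\frac12a(\mu,x):\nabla^2+b(\mu,x)\cdot\nabla$. A continuous $\mathcal M$-valued process $X$ solves **(MP)** if, for all $\phi\in C_b^2$,
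$$M_t(\phi)=X_t(\phi)-X_0(\phi)-\int_0^tX_s\big(A^{X_s}\phi+g(X_s,\cdot)\phi\big)\,ds$$
is a local martingale with
$$\langle M(\phi)\rangle_t=2\int_0^tX_s\big(\gamma(X_s,\cdot)\phi^2\big)\,ds .$$

### Previous results

Existence goes back to Méléard and Roelly [MR]. Dawson's Girsanov theorem [D] handles an interactive growth rate $g$. For constant $\gamma$ and Lipschitz interactive motion, uniqueness is due to Perkins and to Donnelly and Kurtz ([P1], [DK], [P2, Theorem V.5.1]).

Uniqueness for an interactive *branching rate* $\gamma$ is stated as an open problem in [P2, pp. 313–314]. The known cases are:

- finite type spaces [ABBP] and a class of countable ones [BP];
- a restricted class of path-dependent rates [P1];
- for the Fleming–Viot analogue, sampling rates close to a constant [DM];
- in $d=1$, certain piecewise constant rates [JXY], and rates $G(x,u_t(x))$ depending on the local density [LXY].

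Etheridge, Kurtz, Letter, Ralph and Tsui [E+] obtain (MP) as a subsequential limit of locally regulated populations, and note that they know no general uniqueness result. Depperschmidt and Greven [DG] name state-dependent and logistic branching in space as the main challenge for genealogy-valued processes. They leave uniqueness for the genealogical martingale problem on $\mathbb R$ open even for constant coefficients.

### New results

**(H)** For each $m<\infty$, the following hold on $\{\mu(1)\le m\}\times\mathbb R^d$: the functions $a,b,\gamma$ are bounded and Lipschitz in $(\mu,x)$; $a$ is symmetric and uniformly elliptic; $\gamma$ is bounded below by a positive constant; and $g$ is bounded and Borel. In addition, $g$ is bounded above on $\mathcal M\times\mathbb R^d$.

**Theorem 1.** *Assume (H), and let $\mu_0\in\mathcal M$ satisfy $\int|x|^\alpha\mu_0(dx)<\infty$ for some $\alpha>0$. Then (MP) with $X_0=\mu_0$ has exactly one solution in law.*

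For example, one can take $\gamma(\mu,x)=G(x,\int k(x,y)\mu(dy))$ with $G,k$ bounded and Lipschitz and $\inf G>0$, together with logistic competition in $g$. As usual, well-posedness gives the strong Markov property and turns subsequential particle limits into full limits. The theorem does not cover degenerate coefficients, infinite total mass, or the pointwise density dependence of [LXY].

For genealogies, let $\mathbb U^{\mathbb R^d}$ be the space of marked ultrametric measure spaces $\mathfrak u=[U,\mathsf d,\nu]$, where $\nu$ is a finite measure on $U\times\mathbb R^d$ [DGP, DG]. Write $\mu=\nu(U\times\cdot)$. Polynomials are the functions
$$\Phi^{n,\varphi}(\mathfrak u)=\int\varphi\big((\mathsf d_{ij})_{i<j\le n},(x_i)_{i\le n}\big)\,d\nu^{\otimes n},$$
with $\varphi$ of class $C_b^1$ in the distances and $C_b^2$ in the marks. Define
$$\Omega\Phi^{n,\varphi}=\int\Big[\sum_i\big(A_i^\mu+g(\mu,x_i)\big)\varphi+2\sum_{i<j}\partial_{\mathsf d_{ij}}\varphi\Big]d\nu^{\otimes n}+2\sum_{i<j}\int\gamma(\mu,x_i)\,\varphi^{ij}\,d\nu^{\otimes(n-1)},$$
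where $\varphi^{ij}$ is $\varphi$ with sample point $j$ replaced by sample point $i$.

**Theorem 2.** *Assume (H). For every initial state whose mark measure satisfies the moment condition of Theorem 1, the local martingale problem for $\Omega$ has exactly one solution in law with continuous paths.*

### Method

We approximate two arbitrary solutions by particle systems with levels, and force the systems to share their particles of level at most $r$. If their branching rates differ by $\Gamma$, the populations then differ by roughly $\sqrt{\Gamma/r}$. The Lipschitz condition gives $\Gamma\lesssim1/r$.

The forcing costs relative entropy $r^2\Gamma^2$. This does not tend to zero, but it is bounded. Hence all solutions are locally equivalent, and an extremality argument shows that they coincide.

The levels are a variant of the lookdown constructions of [DK, KR]. Coupling with a removable control follows Kulik and Scheutzow [KS]; see [H] for SPDEs. Section 3 uses Gyöngy's mimicking idea [G], and the last step uses the Jacod–Yor theorem [JY].

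## 2. Preliminaries

**Reduction.** Let $\tau_m$ be the first time the total mass reaches $m$. Replacing $\mu$ by $(1\wedge m/\mu(1))\mu$ in the coefficients makes the bounds in (H) uniform and changes nothing before $\tau_m$. Up to $\tau_m\wedge T$, Dawson's transform, with density the stochastic exponential of $\mp\iint g/(2\gamma)\,dM$, removes or inserts $g$. Also, $e^{-t\sup g}X_t(1)$ is a local supermartingale, which excludes explosion.

By standard localization [EK, Sections 4.5–4.6], we may therefore assume that **$g=0$ and the bounds in (H) are uniform in $m$**. In particular $0<\gamma_0\le\gamma\le\bar\gamma$.

Fix $T$, take $\alpha\le1$, and put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $W=\langle x\rangle^\alpha$. Since $|A^\mu W|\le CW$, every solution satisfies $\sup_{t\le T}EX_t(W)\le C$.

**Particle systems.** An *$R$-system* consists of particles with positions $x_i$ and empirical measure $Y=R^{-1}\sum_i\delta_{x_i}$. Particle $i$ diffuses with matrix $a_i$ and drift $b_i$, driven by its own Brownian motion. It dies at rate $R\gamma_i$ and splits in two at rate $R\gamma_i$. The coefficients are predictable and obey the same upper and lower bounds as $a,b,\gamma$. The *error* of the system is
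$$e_t=\max_i\big|(a_i,b_i,\gamma_i)-(a,b,\gamma)(Y_t,x_i)\big| .$$

We use the standard tightness result behind existence ([MR], [P2, Section II.4]).

**(T)** *If $R\to\infty$, $Y_0$ converges in law and $E\int_0^Te_t\,dt\to0$, then the processes $Y$ are tight and every limit point solves (MP) on $[0,T]$. The set $\mathcal S$ of laws of solutions started at $\mu_0$ is nonempty, convex and weakly compact.*

**Lemma 3.** *For $\lambda,\rho\in(0,1]$ there is a partition of $\mathbb R^d$ into at most $C\rho^{-2d/\lambda}$ Borel cells $Q$, with points $x_Q\in Q$, such that every signed measure $\nu$ satisfies*
$$\Big\|\nu-\sum_Q\nu(Q)\delta_{x_Q}\Big\|\le2\rho\,|\nu|(\langle x\rangle^\lambda).$$
*In particular, $\|\nu\|\le\sum_Q|\nu(Q)|+2\rho|\nu|(\langle x\rangle^\lambda)$.*

*Proof.* Take $\{|x|>\rho^{-1/\lambda}\}$ as one cell, and cut its complement into cells of diameter at most $\rho$. ∎

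## 3. Every solution is a limit of particle systems

**Lemma 4.** *There is $\beta=\beta(d,\alpha)>0$ with the following property. For every solution $X$ and times $0=t_0<\dots<t_\ell=T$, the construction below gives $R$-systems such that*
$$\sup_{t\le T}Ee_t^2\le CR^{-\beta},\qquad (Y_{t_1},\dots,Y_{t_\ell})\Rightarrow(X_{t_1},\dots,X_{t_\ell}).$$
*The constant $C$ and the initial law of the system depend neither on $X$ nor on the times.*

We call such a system a *scheme* for $X$.

*Proof.* Let $q$ be the probability density proportional to $\exp(-\langle R^3x\rangle)$. Each derivative of $q$ is bounded by an $R$-dependent multiple of $q$.

Given $X$, let $\mathbf z_t=(z_i)$ be a Poisson process of intensity $RX_t$. Obtain $\mathbf y_t=(y_i)$ by adding independent $q$-distributed vectors to its points. For $t\in[t_j,t_{j+1}]$ put $\mathbf m=(X_{t_1},\dots,X_{t_j})$. The conditional law of $(X_t,\mathbf z_t)$ given $\mathbf m$ and $\mathbf y_t=\mathbf y$ is
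$$\Pi_t(\mathbf m,\mathbf y;d\mu,d\mathbf z)\ \propto\ P(X_t\in d\mu\mid\mathbf m)\,e^{-R\mu(1)}\prod_iq(y_i-z_i)\,\mu(dz_i).$$
(If $X_{t_j}=0$, only the empty configuration occurs.) Define
$$(a_i,b_i,\gamma_i)(t,\mathbf m,\mathbf y)=\int(a,b,\gamma)(\mu,z_i)\,d\Pi_t .$$
For a fixed number of particles, these functions are smooth in $\mathbf y$ with bounded derivatives.

*The dynamics.* Start from the law of $\mathbf y_0$, with empty memory $\mathbf m$. The point $y_i$ diffuses with coefficients $a_i,b_i$ and dies at rate $R\gamma_i$. At rate $R\gamma_i$ it is replaced by two points. One is at $y_i$. The other is at $z_i$ plus a fresh $q$-distributed vector, where $z_i$ is drawn from $\gamma_i^{-1}\gamma(\mu,z_i)\,d\Pi_t$. At time $t_{j+1}$, draw $\mu$ from $\Pi_{t_{j+1}}$ and append it to the memory.

*The marginals.* We claim that at time $t$ this process has the law of $(\mathbf m,\mathbf y_t)$. Let $F$ be a symmetric $C_b^2$ function of configurations which vanishes when the number of points is large. Put
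$$\mathcal G^\mu F(\mathbf z)=\sum_iA_i^\mu F(\mathbf z)+R\sum_i\gamma(\mu,z_i)\big[F(\mathbf z+\delta_{z_i})+F(\mathbf z-\delta_{z_i})-2F(\mathbf z)\big].$$
We have $E[F(\mathbf z_t)\mid X]=\sum_n\frac{R^n}{n!}e^{-RX_t(1)}X_t^{\otimes n}(F)$. Itô's formula, first for product functions and then by approximation, gives
$$E[F(\mathbf z_t)\mid\mathbf m]=E[F(\mathbf z_{t_j})\mid\mathbf m]+\int_{t_j}^tE[\mathcal G^{X_s}F(\mathbf z_s)\mid\mathbf m]\,ds.\tag{1}$$
Indeed, for the generating function $F=\prod_if(z_i)$, both the drift of $e^{-RX(1-f)}$ and the Poisson average of $\mathcal G^XF$ equal $e^{-RX(1-f)}X\big(RA^Xf+R^2\gamma(1-f)^2\big)$.

Apply (1) to $F$ convolved with $q$ in each variable, and condition on $\mathbf y_s$. The result is the forward equation of the dynamics above.

That equation has only one probability solution with a given initial law. To see this, test it against backward solutions for the $n$-point diffusion killed at rate $2R\sum_i\gamma_i$. These solutions are smooth because the coefficients are. One obtains the last-jump integral equation. By iteration, every nonnegative solution dominates the law of the process. The process does not explode, so both have mass one and they agree. Induction on $j$ proves the claim.

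*The error.* Let $S$ be the total length of all birth displacements in $[0,T]$. Since $E\sum_i|y_i-z_i|\le CR^{-2}$, we have $ES\le C/R$. Define $x_i$ as $y_i$ minus the birth displacements along its ancestral line. Then $(x_i)$ is an $R$-system and $|x_i-y_i|\le S$.

Draw $(\mu,\mathbf z)$ from $\Pi_t$. By the claim and Lemma 3,
$$E\Big\|\mu-R^{-1}\sum_i\delta_{z_i}\Big\|\le C\big(\rho^{-d/\alpha}R^{-1/2}+\rho\big).$$
Choosing $\rho$ to be a small negative power of $R$ gives
$$E\big[1\wedge(\|\mu-Y_t\|+\max_i|z_i-x_i|)\big]\le CR^{-\beta}.$$
The coefficients are bounded and Lipschitz, so this bounds $Ee_t^2$. It also shows that each $Y_{t_j}$ is close in probability to the corresponding memory entry. The full memory has the law of $(X_{t_1},\dots,X_{t_\ell})$. ∎

## 4. Levels

Give the initial particles of a scheme independent uniform *levels* $u_i\in[0,R]$. Levels never change. Particle $i$ *rings* at rate $2R\gamma_i$, and each ring carries an independent uniform mark $V\in[0,R]$.

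- If $V<u_i$, the particle dies.
- If $V>u_i$, it has a child of level $V$. A fair coin decides whether mother or child receives the displaced $y$-coordinate.

Let $\mathcal H_t$ be the history with the levels, and the distinction between mother and child, erased.

**Lemma 5.** *After this erasure the process is the original scheme. At fixed times and at ring times, the current levels are independent and uniform given the erased history.*

*Proof.* The motion and the ring rates do not depend on the levels. Suppose the property holds just before particle $i$ rings. Then $u_i$ and $V$ are independent and uniform. So $\{V>u_i\}$ has probability $1/2$ and is independent of the unordered pair $\{u_i,V\}$ and of the other levels. The property therefore survives both a death and, thanks to the coin, a birth. ∎

Fix an integer $p\ge\max(2,5/\beta)$. Let $r\to\infty$ through powers of two, and set
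$$R=r^p,\qquad r_k=2^kr\quad(0\le k\le L,\ r_L=R),\qquad h=r^{-1/2},$$
$$w=W^{1/(4p)},\qquad n_0=8pd/\alpha,\qquad\varepsilon=r^{-1/(32n_0)}.$$
With weight $w$, Lemma 3 uses at most $C\rho^{-n_0}$ cells. Let $\mathcal Q$ be this partition for $\rho=\varepsilon^2$, so that $|\mathcal Q|\le Cr^{1/16}$. Note that $L=O(\log r)$, and hence $\varepsilon L^2\to0$.

**Lemma 6.** *Let $1\le K\le\log r$. With probability at least $1-C_0/K-o(1)$, uniformly in $K$, the following hold for all $t\le T$.*

**(G1)** *$Y_t(W)\le K$, and $\sum_{u_i\le r_k}w(x_i)^2\le4Kr_k$ for all $k$.*

**(G2)** *If $s\in h\mathbb Z_+$ and $s\le t\le s+2h$, then $\|Y_t-Y_s\|\le\varepsilon$, and each particle is within $\varepsilon$ of its ancestor's position at time $s$.*

**(G3)** *$\int_0^te_s^2\,ds\le r^{-4}$.*

*Proof.* (G3) follows from Markov's inequality. In the filtration $\mathcal H$ the branching is critical, so $e^{-Ct}Y_t(W)$ is a supermartingale. Hence $Y(W)$ exceeds $K$ with probability at most $C_0/K$. We work before that time.

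Fix a grid time $s$, and write $x_i(s)$ for the ancestral positions. For every $n$ there is $C_n$ such that
$$e^{-C_n(t-s)/h}\sum_i\big(h+|x_i(t)-x_i(s)|^2\big)^n$$
is a supermartingale. Its initial mean is at most $CRh^n$. So some displacement exceeds $h^{1/4}$ during $[s,s+2h]$ with probability at most $C_n'Rh^{n/2}$.

For $Q\in\mathcal Q$, the mass descended from the particles in $Q$ at time $s$ is a martingale. Its jumps have size $1/R$ and its bracket grows at rate at most $CK$. By Freedman's inequality, it moves by more than $h^{1/4}$ during $[s,s+2h]$ with probability at most $2\exp(-cr^{1/4}/K)$.

For large $n$, these probabilities sum to $o(1)$ over all $s$ and $Q$. Outside these events, Lemma 3 gives
$$\|Y_t-Y_s\|\le(K+|\mathcal Q|)h^{1/4}+CK\varepsilon^2\le\varepsilon .$$
This proves (G2).

Finally, $w(x_i)^2\le(KR)^{1/(2p)}\le\sqrt{Kr}$. By Lemma 5 and Bernstein's inequality, at a given grid time or ring time the sum in (G1) exceeds $2Kr_k$ with probability at most $e^{-c\sqrt r}$. With probability $1-o(1)$ there are at most $R^3$ such times. Between them the weights change by a factor of at most 2, by (G2). ∎

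## 5. The coupling and the proof of Theorem 1

Take two solutions, with laws $P^1,P^2\in\mathcal S$, and their schemes for the same times $t_1,\dots,t_\ell$. Fix $K\ge1$.

Start both schemes from the same particles and levels. A particle is *common* while it is alive in both systems, and *unmatched* while it is alive in exactly one. It has a position $x_i^j$ in each system $j$ that contains it.

Each particle carries one Brownian motion, used by both systems. It also carries a Poisson process of proposed rings $(t,V,\theta)$, with intensity $2\,dt\,dV\,d\theta$ on $[0,T]\times[0,R]\times[0,\bar\gamma]$. System $j$ accepts a ring if it contains the particle and $\theta\le\gamma_i^j$. A child belongs to the systems that accepted its birth. All other random choices are made independently.

Up to a stopping time $\zeta$ we **force** system 2 in two ways:

1. If $u_i\le r$ and $V\le r$, it uses the threshold $\gamma_i^1$ instead of $\gamma_i^2$.
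2. If $u_i\le r$, the particle receives the extra drift $-\sqrt r\,\Delta_i$, where $\Delta_i=x_i^2-x_i^1$.

Thus every particle of level at most $r$ is common until $\zeta$. Put
$$D_t=\|Y_t^1-Y_t^2\|,\qquad Z_t=\max_{i\text{ common}}|\Delta_i|,\qquad e_t=e_t^1+e_t^2,\qquad\Gamma_t=D_t+Z_t+e_t .$$
Let $\zeta$ be the infimum of the times $t\le T$ at which one of the following occurs, with $\inf\emptyset=\infty$:

- system 1 violates (G1)–(G3) with constant $K$;
- system 2 violates (G1)–(G3) with constant $\log r$;
- $\int_0^t(D_s+Z_s)^2ds\ge1/r$.

The coefficients are Lipschitz between rings, and the ring rate per particle is bounded. So the joint process is well defined. Call its law $\mathbb P$. Under $\mathbb P$, system 1 is the scheme for $P^1$.

For common particles,
$$|(a_i^1,b_i^1,\gamma_i^1)-(a_i^2,b_i^2,\gamma_i^2)|\le C\Gamma.\tag{2}$$
Write $t_*=h(\lfloor t/h\rfloor-1)^+$. If $h\le t<\zeta$, then some $s\in[t_*,t_*+h]$ has $D_s+Z_s\le r^{-1/4}$. If $t<h$, this holds for $s=0$. Ancestors of common particles are common, so (G2) gives
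$$D_t+Z_t\le9\varepsilon\qquad(t<\zeta).\tag{3}$$

Set $D,Z,e,\Gamma$ equal to zero from $\zeta$ on. For $q=1,2$ write
$$[f]_q=\Big(\mathbb E\int_0^T|f_t|^q\,dt\Big)^{1/q}.$$
From now on constants may depend on $K,T,\mu_0$ and the coefficients, but not on $r$ or on $t_1,\dots,t_\ell$.

**Proposition 7.** *For all large $r$, $[\Gamma]_2\le C/r$.*

This is proved in Section 6.

*Proof of Theorem 1.* Define $\mathbb Q$ from $\mathbb P$ by a Girsanov transformation on $[0,\zeta\wedge T]$ with two parts. First, multiply by $\gamma_i^2/\gamma_i^1$ the intensity of the rings with $u_i\le r$, $V\le r$ and $\theta\le\gamma_i^1$. Second, shift the Brownian motions so as to cancel the extra drift. The integrands are bounded for fixed $r$, by (G1) and (3).

Under $\mathbb Q$, system 2 has its unforced dynamics, so it is the scheme for $P^2$. The relative entropy is
$$\operatorname{Ent}(\mathbb P|\mathbb Q)=\mathbb E\int_0^{\zeta\wedge T}\sum_{u_i\le r}\Big[2r\Big(\gamma_i^1\log\frac{\gamma_i^1}{\gamma_i^2}-\gamma_i^1+\gamma_i^2\Big)+\frac r2\big|(a_i^2)^{-1/2}\Delta_i\big|^2\Big]dt .$$
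The sum has at most $4Kr$ terms. By (2) and Proposition 7,
$$\operatorname{Ent}(\mathbb P|\mathbb Q)\le Cr^2[\Gamma]_2^2\le C_K.\tag{4}$$

Consider the three causes of $\zeta\le T$. The first has $\mathbb P$-probability at most $C_0/K+o(1)$. The second has $\mathbb Q$-probability $o(1)$. It therefore has $\mathbb P$-probability $o(1)$, by (4) and the entropy inequality
$$\mathbb P(A)\le\frac{\operatorname{Ent}(\mathbb P|\mathbb Q)+\log2}{\log(1+1/\mathbb Q(A))}.$$
The third has $\mathbb P$-probability at most $r[\Gamma]_2^2=o(1)$. Hence $\mathbb P(\zeta\le T)\le C_0/K+o(1)$.

Let $F$ be a bounded Lipschitz function of the values at $t_1,\dots,t_\ell$. By (4),
$$\mathbb E_{\mathbb P}F(Y^2)\le\log\mathbb E_{\mathbb Q}e^{F(Y^2)}+C_K .$$
Let $r\to\infty$, using (3) and Lemma 4. We obtain
$$E^1F\le\log E^2e^F+C_K+2C_0\|F\|_\infty/K .$$
The constants do not depend on the times. So this extends, by approximation in $L^1(P^1+P^2)$, to all bounded measurable functions of the path on $[0,T]$.

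If $P^2(A)=0$, take $F=\lambda1_A$, let $\lambda\to\infty$, and then let $K\to\infty$. This gives $P^1(A)=0$. Thus **any two solutions are equivalent on every finite time interval.**

By (T) and the Krein–Milman theorem, $\mathcal S$ has an extreme point $P$. The initial condition and the brackets are almost sure properties. So $P$ is also extreme among all laws under which every $M(\phi)$ is a local martingale.

The Jacod–Yor theorem ([JY], [J, Theorem 11.2]) says that for such a law the initial $\sigma$-field is trivial, and the constants together with the $M(\phi)$ generate the martingale space $H^1$ as a stable subspace. In particular, every $P$-martingale is continuous.

Let $P'\in\mathcal S$, with density process $\Lambda$ relative to $P$. Then $\Lambda$ is continuous and $\Lambda_0=1$. Since $M(\phi)$ is a local martingale under both laws, $\langle\Lambda,M(\phi)\rangle=0$. Let $\tau=T\wedge\inf\{t:|\Lambda_t-1|\ge1/2\}$. Both measures $(1\pm(\Lambda_\tau-1))P$ belong to $\mathcal S$. Extremality forces $\Lambda_\tau=1$, hence $\tau=T$ and $\Lambda_T=1$. As $T$ is arbitrary, $P'=P$. ∎

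## 6. Proof of Proposition 7

Put $\mathcal E=[\Gamma]_2+1/r$, which is finite. By (G3), $[e]_2\le2r^{-2}$. Pathwise bounds below refer to times before $\zeta$.

### Step 1. Positions of common particles

Let $n=32p$ and $\Sigma=\sum_{\text{common}}(1+u_i)^{-3}|\Delta_i|^n$.

A common particle has common children at rate at most $2\gamma_i^1\,dV$ on $V>u_i$. It ceases to be common at rate at least $2\gamma_i^1u_i$. Its rings therefore contribute at most
$$\gamma_i^1(1-u_i)(1+u_i)^{-3}|\Delta_i|^n$$
to the drift of $\Sigma$. This damps the terms with $u_i>r$, and the extra drift damps those with $u_i\le r$.

By ellipticity, (2) also holds for the square roots of $a_i^1$ and $a_i^2$. Using $|\Delta_i|\le\Gamma$ and Hölder's inequality over at most $KR$ particles, the drift of $\Sigma$ is at most
$$-\sqrt r\,\Sigma+C\Gamma^2R^{2/n}\Sigma^{1-2/n}.$$
Apply Itô's formula to the concave function $(\Sigma+\eta)^{2/n}$, take expectations, and let $\eta\downarrow0$. This gives $\sqrt r\,\mathbb E\int_0^{\zeta\wedge T}\Sigma^{2/n}dt\le CR^{2/n}[\Gamma]_2^2$. Since $Z^2\le(1+R)^{6/n}\Sigma^{2/n}$ and $R^{8/n}=r^{1/4}$,
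$$[Z]_2\le Cr^{-1/8}\mathcal E.\tag{5}$$

### Step 2. A Duhamel formula for unmatched particles

For $v=r_l$ with $1\le l\le L$, and for $0\le u\le v$, define
$$\Psi(\tau,u)=(1-u/v)e^{-u\tau},\qquad\psi=-\partial_u\Psi .$$
Set both to zero for $u>v$. Then
$$\psi(0,u)=\frac{1_{u\le v}}v,\qquad\partial_\tau\psi=\Psi-u\psi,\qquad\psi\ge0,\qquad u\psi+|\partial_\tau\psi|\le Ce^{-u\tau/2}.\tag{6}$$

Fix $t$. For a particle alive at a time $s\in[t_*,t]$, let $\bar x_i$ be the position of its ancestor at time $t_*$. We use system 1 if that ancestor was then alive in it, and system 2 otherwise. Put
$$\bar\gamma_i=\gamma(Y^1_{t_*},\bar x_i),\qquad\tau_i=2\bar\gamma_i(t-s).$$
By (G2) and (3),
$$|x_i^j-\bar x_i|\le10\varepsilon,\qquad|\gamma_i^j-\bar\gamma_i|\le C(\varepsilon+e_s).\tag{7}$$
In particular, the weights $w$ and $w^2$ at $x_i^j$ and at $\bar x_i$ differ by a factor of at most 2.

Consider the measure
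$$H_s=\sum_{\text{unmatched}}\sigma_i\,\psi(\tau_i,u_i)\,\delta_{\bar x_i}$$
in two versions. In the *unsigned* version, $\sigma_i=1$. In the *signed* version, $\sigma_i=1$ for system 1 and $\sigma_i=-1$ for system 2.

Every jump of $H$ is the appearance or disappearance of one unmatched particle. We assign the jump to *layer* $k$ if that particle's level lies in $(r_{k-1},r_k]$. On $\{t_*<\zeta\}$,
$$H_{t\wedge\zeta}=H_{t_*}+\mathsf F+\mathsf S+\sum_{k=1}^lM^k.\tag{8}$$
Here $M^k$ is the compensated sum of the layer-$k$ jumps, and $\mathsf S$ is the compensator of the jumps caused by rings of common particles. The term $\mathsf F$ collects the time derivative of $\psi$ and the compensator of the rings of unmatched particles. By (6),
$$\mathsf F=2\int_{t_*}^{t\wedge\zeta}\sum_{\text{unmatched}}\sigma_i(\gamma_i-\bar\gamma_i)\,\partial_\tau\psi(\tau_i,u_i)\,\delta_{\bar x_i}\,ds .$$
We regard the terms of (8) as processes indexed by $t$, equal to zero when $t_*\ge\zeta$.

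For $f\in\{w,w^2\}$ define
$$N_k^f(s)=\frac{1_{s<\zeta}}{r_k}\sum_{\text{unmatched},\ u_i\le r_k}f(x_i).$$
By (G1), $N_k^f\le C\log r$. Also define $\mathcal K_k\varphi(t)=\int_0^tr_ke^{-cr_k(t-s)}\varphi_s\,ds$. Young's inequality gives $[\mathcal K_k\varphi]_q\le C[\varphi]_q$.

A layer-$k$ jump at time $s$ has mass at most $Cr_k^{-1}e^{-cr_k(t-s)}$. It comes from a ring with $u_i\le r_k$ and $V\le r_k$. By (G1) and (2), the $f$-weighted rate of such jumps is at most $Cr_k^2\Gamma$ from common particles. From unmatched particles it is at most $Cr_k^2N_k^f$. Together with (7), this gives
$$|\mathsf S|(f)\le C\sum_{k\le l}\mathcal K_k\Gamma,\qquad|\mathsf F|(f)\le C\sum_{k\le l}\mathcal K_k\big(\varepsilon N_k^f+e\log r\big).\tag{9}$$
Moreover $|H_{t_*}|(f)\le1/r$. Indeed, it vanishes if $t_*=0$, and otherwise it is at most $CR(\log r)e^{-crh}$.

Finally, let $\Xi^k$ be the sum of the squares of the $w$-weighted masses of the layer-$k$ jumps. The same bounds give
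$$[\Xi^k]_1\le Cr_k^{-1}\big[\Gamma+N_k^{w^2}\big]_1.\tag{10}$$

### Step 3. Counting unmatched particles

Use the unsigned version. Then $H\ge0$ and $N_l^f(t)\le2H_{t\wedge\zeta}(f)$. Put
$$A_1=\max_l\,[N_l^{w^2}]_1/l,\qquad A_2=\max_l\,[N_l^w]_2/l .$$
Both are finite.

Test (8) against $w^2$ and take expectations. The martingales vanish, and (9) gives $A_1\le C\mathcal E+C\varepsilon L^2A_1$. Thus $A_1\le C\mathcal E$, and (10) becomes
$$[\Xi^k]_1\le Ck2^{-k}\mathcal E/r.\tag{11}$$

Next test (8) against $w$. Since $[M^k(w)]_2^2=[\Xi^k]_1$ and $1/r\le\mathcal E$, we have $\sum_k[M^k(w)]_2\le C\mathcal E$. Hence $A_2\le C\mathcal E+C\varepsilon L^2A_2$, and so
$$[N_k^w]_2\le Ck\,\mathcal E.\tag{12}$$

From now on use the signed version with $v=R$. By (7), for $t<\zeta$,
$$D_t\le\|H_t\|+KZ_t+C\varepsilon N_L^w(t).$$
Combining (5), (8), (9) and (12), we get
$$[D]_2\le\sum_k\big[\|M^k\|\big]_2+\big[\|\mathsf S\|\big]_2+o(1)\mathcal E+C/r.\tag{13}$$

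### Step 4. Cancellation in the martingales

Let $U$ be the sum of the absolute $w$-weighted masses of the layer-$k$ jumps, and let $\tilde U$ be its compensator. Then
$$|M^k|(w)\le(U-\tilde U)+2\tilde U,\qquad\tilde U\le C\mathcal K_k(\Gamma+N_k^w),\qquad[U-\tilde U]_2^2=[\Xi^k]_1 .$$
By (11) and (12), $\big[|M^k|(w)\big]_2\le Ck\mathcal E$.

For any partition, $\sum_Q[M^k(Q)]_2^2\le[\Xi^k]_1$. Lemma 3 and the Cauchy–Schwarz inequality therefore give
$$\big[\|M^k\|\big]_2\le C\rho k\,\mathcal E+C\big(\rho^{-n_0}k2^{-k}\mathcal E/r\big)^{1/2}.$$
Choose $\rho=\eta2^{-k/(2n_0)}$ with $\eta\in(0,1)$, and sum over $k$:
$$\sum_k\big[\|M^k\|\big]_2\le C\eta\,\mathcal E+C_\eta(\mathcal E/r)^{1/2}.\tag{14}$$
The first constant does not depend on $\eta$.

### Step 5. Cancellation in the source

Suppose only system 1 accepts a ring of a common particle. The result is either a new unmatched child in system 1, or the particle itself left unmatched in system 2. The opposite case is symmetric. Rings with $u_i,V\le r$ contribute nothing. Hence
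$$\mathsf S=2\int_{t_*}^{t\wedge\zeta}\sum_{\text{common}}(\gamma_i^1-\gamma_i^2)\,G(\tau_i,u_i)\,\delta_{\bar x_i}\,ds,$$
where $G(\tau,u)=\Psi(\tau,u\vee r)-u\psi(\tau,u)1_{u>r}$.

For $u>r$ we have $G=\partial_u(u\Psi)$, so $\int_0^RG\,du=0$. Now let $v$ range over $[r,R]$, and put $\chi_v(u)=1_{u\le v}-v/R$. Then
$$G(\tau,u)=r\psi(\tau,r)\,\chi_r(u)-\int_r^R\partial_v^2\big(v\Psi(\tau,v)\big)\,\chi_v(u)\,dv,$$
because both sides have mean zero and the same distributional derivative in $u$.

The functions $v\psi(\tau,v)$ and $v\,\partial_v^2(v\Psi(\tau,v))$, and their images under $\tau\partial_\tau$, are bounded by $Ce^{-v\tau/2}$. Evaluate them at $\tau=2\gamma(Y^1_{t_*},\bar x)(t-s)$. As functions of $\bar x$, they then have supremum and Lipschitz constant at most $Ce^{-cv(t-s)}$.

By (G1), $\sum_{\text{system 1}}w(x_i^1)|\chi_v(u_i)|\le Cv$. Replacing $\bar x_i$ by $x_i^1$ using (7), and applying the Minkowski and Young inequalities, we obtain
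$$\big[\|\mathsf S\|\big]_2\le CL\Big(\varepsilon\mathcal E+\sup_{r\le v\le R}\big[\|\Theta(v)\|\big]_2\Big),\tag{15}$$
where
$$\Theta_s(v)=\frac{1_{s<\zeta}}v\sum_{\text{common}}(\gamma_i^1-\gamma_i^2)\,\chi_v(u_i)\,\delta_{x_i^1}.$$

The variables $\chi_v(u_i)$ are centred, but $Y^2$ depends on the levels of system 1. We handle this by a union bound over the possible values of a discretization of $Y^1-Y^2$.

Fix $s$ and $v$. Let $\nu_s$ be obtained from $R^{-1}\sum_{\text{unmatched}}\sigma_i\delta_{x_i}$ by moving each atom to the point $x_Q$ of its cell in $\mathcal Q$. By Lemma 3 and (3),
$$\|Y_s^1-Y_s^2-\nu_s\|\le KZ_s+2\varepsilon^2N_L^w,\qquad\|\nu_s\|\le\min(N_L^w,C\varepsilon).\tag{16}$$
The measure $\nu_s$ lies in the deterministic set
$$\mathcal V=\Big\{\sum_Qc_Q\delta_{x_Q}:\ Rc_Q\in\mathbb Z,\ |c_Q|\le r\Big\},\qquad\log|\mathcal V|\le Cr^{1/16}\log r .$$

Extend $\gamma$ to a bounded Lipschitz function on signed measures, and put
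$$f^\nu(x)=\gamma(Y_s^1,x)-\gamma(Y_s^1-\nu,x).$$
Then $|f^\nu|\le C\|\nu\|$. For fixed $\nu$, this function is determined by the erased history of system 1. By Lemma 5 and Bernstein's inequality, on $\{Y_s^1(1)\le K\}$ the bound
$$\Big|\sum_{\text{system 1},\ x_i^1\in Q}f^\nu(x_i^1)\chi_v(u_i)\Big|\le\|\nu\|\,v^{3/4}\tag{17}$$
fails with conditional probability at most $2e^{-c\sqrt v}$. So, outside an event of probability at most $e^{-c'\sqrt r}$, it holds on $\{s<\zeta\}$ for all $Q\in\mathcal Q$ and all $\nu\in\mathcal V$. In particular it holds for $\nu=\nu_s$.

Off the exceptional event we estimate $\Theta_s(v)$ in three moves. Choose $k\ge1$ with $r_{k-1}\le v\le r_k$.

- Replace $\gamma_i^1-\gamma_i^2$ by $f^{\nu_s}(x_i^1)$. By (16), this costs at most $C(Z+e+\varepsilon N_L^w)$.
- Extend the sum to all particles of system 1. This costs at most $C\|\nu_s\|(N_k^w+N_L^w)\le C\varepsilon(N_k^w+N_L^w)$.
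- By (17) and Lemma 3, the resulting measure has norm at most $C\|\nu_s\|(|\mathcal Q|v^{-1/4}+\varepsilon^2)\le C\varepsilon N_L^w$.

On the exceptional event, $\|\Theta_s(v)\|\le C$. By (5) and (12) we conclude that $\big[\|\Theta(v)\|\big]_2\le C\varepsilon L\mathcal E$. Then (15) gives
$$\big[\|\mathsf S\|\big]_2\le C\varepsilon L^2\mathcal E=o(1)\mathcal E.\tag{18}$$

### Step 6. Conclusion

By (5), (13), (14) and (18),
$$\mathcal E\le(C\eta+o(1))\,\mathcal E+C_\eta(\mathcal E/r)^{1/2}+C/r .$$
Choose $\eta$ small and then $r$ large. The first term is absorbed, and $\mathcal E\le C/r$ follows. ∎

## 7. Proof of Theorem 2

Let $\mathfrak U$ be a solution and $X$ its mark measure. Applying $\Omega$ to products shows that $X$ solves (MP), and that
$$d\langle\Phi^{n,\varphi}(\mathfrak U),X(\phi)\rangle=2\int\sum_i\gamma(X,x_i)\phi(x_i)\,\varphi\,d\nu^{\otimes n}\,dt .$$
So the Girsanov transform of Section 2 also removes $g$ from $\Omega$. We may again assume that $g=0$ and that the bounds are uniform.

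**Existence.** Take the $R$-system with zero error, started from a Poisson sample of intensity $R\nu_0$, and record the genealogical distances. Its generator on $\Phi^{n,\varphi}$ is $\Omega\Phi^{n,\varphi}+O((1+Y(1))^n/R)$, and its jumps are $O(1/R)$. It therefore suffices to check compact containment, for which we use the criterion of [DGP].

Masses and marks are controlled by the supermartingale $e^{-Ct}Y_t(W)$. Given $\eta>0$, choose finitely many $\eta$-balls of the initial space carrying almost all of its mass. The mass descended from their complement is a martingale, so it stays small with high probability. This controls distances on $[0,T]$ and covering numbers for $t\le\eta$.

For $t\ge\eta$, the population is covered by families of diameter at most $4\eta$. These descend from the particles at time $\eta(\lfloor t/\eta\rfloor-1)$ whose families survive for time $\eta$. A family size is a time-changed critical birth and death process with rate at least $R\gamma_0$. It survives that long with probability at most $1/(R\gamma_0\eta)$. So the expected number of these families is bounded uniformly in $R$, and compact containment follows.

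**Uniqueness.** We first note that Theorem 1 also gives uniqueness for the forward equation. With $\ell=1$, the proof of Lemma 4 uses only the one-dimensional laws of $X$, through identity (1) and the bound on $EX_t(W)$. Given any measurable family of laws with these two properties, it produces $R$-systems with vanishing error whose laws at times $0$ and $T$ converge to the given ones. By (T) and Theorem 1, *such a family is determined by its initial law*.

We now encode the genealogy in additional spatial coordinates. Let $c(s)=e^s$ for $s\le0$ and $c(s)=1+s$ for $s\ge0$. Given $\mathfrak U_t=[U,\mathsf d,\nu]$, the kernel
$$c(t-\mathsf d/2)=\tfrac12\int_0^\infty c'(t-s/2)\,1_{\mathsf d\le s}\,ds$$
is positive semidefinite, because $\mathsf d\le s$ is an equivalence relation. Let $\xi:U\to\mathbb R^m$ be a measurable centred Gaussian field whose coordinates are independent and have this covariance. Let $\hat X_t$ be the image of $\nu$ under $(u,x)\mapsto(x,\xi(u))$.

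For $F=\varphi(x_1,\dots,x_n)\exp(\mathrm i\sum_j\lambda_j\cdot\xi_j)$ we have $E[\hat X_t^{\otimes n}(F)\mid\mathfrak U_t]=\Phi^{n,\varphi_t}(\mathfrak U_t)$, where
$$\varphi_t=\varphi\,\exp\Big(-\frac{1+t}2\sum_j|\lambda_j|^2-\sum_{i<j}\lambda_i\cdot\lambda_j\,c(t-\mathsf d_{ij}/2)\Big).$$
This function satisfies
$$\Big(\partial_t+2\sum_{i<j}\partial_{\mathsf d_{ij}}\Big)\varphi_t=-\tfrac12\sum_j|\lambda_j|^2\varphi_t ,$$
which is the action of $\frac12\sum_j\Delta_{\xi_j}$ on $F$. Also, identifying two sample points identifies their Gaussian marks.

Apply Itô's formula to $e^{-RX_t(1)}\Phi^{n,\varphi_t}(\mathfrak U_t)$, and extend to general test functions by Fourier inversion and approximation. This shows that the laws of $\hat X_t$ satisfy (1) on $\mathbb R^{d+m}$, with coefficients $\operatorname{diag}(a,I)$, $(b,0)$ and $\gamma$. These coefficients satisfy (H), and the moment bound holds. Hence, for every $m$, the law of $\hat X_t$ is determined by $\mathfrak U_0$.

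As $m\to\infty$, $\xi_i\cdot\xi_j/m\to c(t-\mathsf d_{ij}/2)$ in probability, and $c$ is strictly increasing. Therefore $E[f(X_t(1))\Phi^{n,\varphi}(\mathfrak U_t)]$ is determined for all polynomials and all $f\in C_c([0,\infty))$. These expectations determine the law of $\mathfrak U_t$ [DGP].

The moment condition is preserved in time. So uniqueness of the one-dimensional laws from all admissible initial states gives uniqueness in law [EK, Theorem 4.4.2]. ∎
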